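\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsthm, amsmath, amsfonts, amssymb}
\usepackage{url, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Almost all $p$-adic gamma values are irrational%
\footnotetext{2020 \emph{Mathematics subject classification}: Primary 11J72; Secondary 11J61, 11S80.}%
\footnotetext{\emph{Key words and phrases}: $p$-adic gamma function, irrationality, interpolation determinants, zero estimates.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma_p$ be Morita's $p$-adic gamma function. We show that, for every prime $p$ and every large integer $N$ coprime to $p$, at most
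\[
\exp\big(9\sqrt{\log N\,\log\log N}\,\big)
\]
of the $N$ numbers $\Gamma_p(1/N),\Gamma_p(2/N),\dots,\Gamma_p(N/N)$ are rational.
We also bound the number of algebraic values of small degree.
The argument rests on an interpolation determinant in many variables, a cancellation of factorials along a hyperplane, and a zero estimate for periodic sets.
\end{abstract}

\section{Introduction}

Fix a prime $p$. Morita's gamma function \cite{Mor1975} is the continuous function $\Gamma_p\colon\bbZ_p\to\bbZ_p^\times$ whose values at the positive integers are
\[
\Gamma_p(m)=(-1)^m\prod_{\substack{0<j<m\\ p\nmid j}}j .
\]
Which of its values at rational points are rational, or algebraic? As with Euler's gamma function, these values have a geometric meaning. They describe the action of Frobenius on the cohomology of Fermat curves \cite{Col1990}, and they enter a $p$-adic version of the Chowla--Selberg formula \cite{Ogu1990}.

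Some of them are algebraic. By the formula of Gross and Koblitz \cite{GK1979}, the product of the values of $\Gamma_p$ at the distinct fractional parts of $a/N,\,pa/N,\,p^2a/N,\dots$ is essentially a Gauss sum. In particular, $\Gamma_p(a/N)$ is algebraic when $N$ divides $p-1$. For a given $p$ this covers only finitely many $N$, and for the others the formula does not separate the individual factors.

In the opposite direction, Andr\'e \cite{And1996} used $G$-functions to study $p$-adic periods of elliptic curves, to which certain gamma values with small denominators are related. More is known about the higher logarithmic derivatives of $\Gamma_p$, which are expressed through $p$-adic Hurwitz zeta values; see the work of Calegari \cite{Cal2005}, Beukers \cite{Beu2008}, and Kawashima and Po\"els \cite{KP2026}. For Euler's function, Chudnovsky \cite{Chu1984} proved that $\Gamma(1/3)$ and $\Gamma(1/4)$ are transcendental, and a recent preprint \cite{Xia2026} deduces algebraic independence results for all denominators from period theorems released by OpenAI. These last statements concern complex numbers only.

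For integers $N\ge3$ and $D\ge1$ with $p\nmid N$, put
\[
M_p(N,D):=\#\big\{a\in\{1,2,\dots,N\}:\ \Gamma_p(a/N)\ \text{is algebraic of degree at most}\ D\big\}.
\]
Thus $M_p(N,1)$ counts the rational values. We prove that they are very rare.

\begin{theorem}\label{main_thm}
For every prime $p$ and every integer $N\ge N_0(p)$ coprime to $p$, we have
\[
M_p(N,1)\le\exp\big(9\sqrt{\log N\,\log\log N}\,\big).
\]
\end{theorem}

No condition is imposed on the class of $p$ modulo $N$. Theorem~\ref{main_thm} is a special case of the following estimate, in which $d$ is a free parameter.

\begin{theorem}\label{gen_thm}
For every prime $p$ there is a constant $c=c(p)\ge1$ such that
\[
M_p(N,D)\le N^{2/(d+1)}\big(c\,d^3D^{d+3}\log N\big)^{4d}
\]
for all integers $d\ge2$, $D\ge1$ and $N\ge3$ with $p\nmid N$.
\end{theorem}

Hence $M_p(N,D)\le N^{o(1)}$ whenever $D=N^{o(1)}$. The choice $d=3$ shows that, for large $N$, all but at most $N^{3/4}$ of the values $\Gamma_p(a/N)$ are either transcendental or algebraic of degree greater than $N^{1/300}$. These results fall short of a full answer to the opening question: they do not prove that any value is transcendental, and they do not decide the irrationality of a prescribed value.

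\medskip
Here is the plan of the proof. If $\Gamma_p(\theta)$ is rational, then so is $\Gamma_p(\theta+k)$ for every integer $k$. Many rational values therefore give many rational points on the graph of a $p$-adic analytic function. However, the logarithmic height of $\Gamma_p(\theta+k)$ grows like $k\log k$, while interpolation gains only a constant multiple of $k$. We cannot keep $k$ small, because nothing is known about the heights of the numbers $\Gamma_p(\theta)$. We therefore consider a product of $d+1$ gamma functions whose arguments have a fixed sum. The factorials cancel in such a product, and by the pigeonhole principle fixing the sum reduces the number of available points by a factor of at most $N$. In \S\ref{sec2} we select a suitable affine subspace on which the sum is constant, and attach to it an interpolation determinant $\Delta_n$ in the sense of Laurent \cite{Lau1991}.

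Three properties of $\Delta_n$ are needed.
\begin{itemize}
\item If it is non-zero, its conjugates cannot be too small $p$-adically. This is shown in \S\ref{sec3}, using a basis of binomial polynomials.
\item On average its conjugates are $p$-adically very small. This is shown in \S\ref{sec4}, using a basis of monomials.
\item It is non-zero for some choice of interpolation points. This is shown in \S\ref{sec5}.
\end{itemize}
The theorems are deduced in \S\ref{sec6}.

The use of binomial polynomials goes back to Fel'dman \cite{Fel1968}. Fischler, Lai, Sprang and Zudilin \cite{FLSZ2026} likewise estimate one determinant in two bases, and derive its non-vanishing from the absence of rational solutions to a difference equation. In several variables we also need a zero estimate for polynomials. Its proof adapts the chain argument of Masser \cite{Mas1981} and Philippon \cite{Phi1986} to a periodic set which has no group structure.

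\medskip
\noindent\textbf{Declaration of generative AI use.}
The proofs and the text of this paper were produced by an AI system.

\section{Construction}\label{sec2}

We use two classical properties of $\Gamma_p$; see \cite{Mor1975} or \cite[Chapter~7]{Rob2000}. First,
\begin{equation}\label{feq}
\Gamma_p(x+1)=
\begin{cases}
-x\,\Gamma_p(x)&\text{if}\ x\in\bbZ_p^\times,\\
-\Gamma_p(x)&\text{if}\ x\in p\bbZ_p.
\end{cases}
\end{equation}
Second, in a neighbourhood of $0$ the function $\Gamma_p$ is the sum of a convergent power series with coefficients in $\bbQ_p$ and constant term $1$. We may therefore fix a power $q\ge p$ of $p$, depending only on $p$, such that the function $g(z):=\Gamma_p(qz)$ satisfies
\begin{equation}\label{analytic}
g(z)=\gamma(pz)\quad\text{for all}\ z\in\bbZ_p,\qquad\text{where}\ \gamma\in\bbZ_p[[w]].
\end{equation}
By \eqref{feq}, for $z\in\bbZ_p$ we have $g(z+1)=\rho(z)g(z)$ with
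\[
\rho(z):=(-1)^q\prod_{\substack{0<j<q\\ p\nmid j}}(qz+j).
\]
This polynomial has no zero in $\bbZ_p$. More generally, $g(z+k)=\rho_k(z)g(z)$ for $k\in\bbZ$, where
\[
\rho_k(z):=\prod_{l=0}^{k-1}\rho(z+l)\quad\text{if}\ k\ge0,\qquad
\rho_k(z):=\prod_{l=k}^{-1}\rho(z+l)^{-1}\quad\text{if}\ k<0.
\]

Fix $N$ and $D$ as in Theorem~\ref{gen_thm}, write $M=M_p(N,D)$, and let
\[
\Omega:=\big\{z\in\tfrac1N\bbZ:\ g(z)\ \text{is algebraic of degree at most}\ D\big\}\subset\bbZ_p .
\]
By \eqref{feq}, the degree of $\Gamma_p(a/N)$ depends only on $a$ modulo $N$. Since multiplication by $q$ permutes $\frac1N\bbZ/\bbZ$, the set $\Omega$ consists of exactly $M$ classes modulo $\bbZ$. The values of $g$ on $\Omega$ generate a number field $K\subset\bbQ_p$.

Let $d$ and $J$ be integers with $2\le d\le N$ and $J\ge2$; the value of $J$ will be specified in \S\ref{sec6}. Put
\begin{equation}\label{def_tau}
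t:=2dJ^2\quad\text{and}\quad\tau:=(4d)^d\,t .
\end{equation}
From now until the end of \S\ref{sec5} we assume that
\begin{equation}\label{hypo}
M>2\,(2N)^{2/(d+1)}\,\tau^2 .
\end{equation}

We work in $\bbQ^{d+1}$, with coordinates $x_0,\dots,x_d$, and write $B_r=[-r,r]^{d+1}$. A \emph{flat} is a non-empty affine subspace $Z\subset\bbQ^{d+1}$ on which $x_0+\dots+x_d$ is constant. To a flat $Z$ we attach
\[
\Lambda_Z:=(Z-Z)\cap\bbZ^{d+1}\quad\text{and}\quad X_Z:=Z\cap\Omega^{d+1}.
\]
The lattice $\Lambda_Z$ has rank $\dim Z$. The set $X_Z$ is a union of finitely many cosets of $\Lambda_Z$, and we denote their number by $\kappa(Z)$. Define the densities
\[
\lambda(Z):=\lim_{r\to\infty}\frac{|\Lambda_Z\cap B_r|}{r^{\dim Z}}>0
\quad\text{and}\quad
\mu(Z):=\lim_{r\to\infty}\frac{|X_Z\cap B_r|}{r^{\dim Z}}=\kappa(Z)\lambda(Z).
\]
The projection of $Z$ to a suitable set of $\dim Z$ coordinates is injective, so that
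\begin{equation}\label{mu_upper}
\mu(Z)\le(2M)^{\dim Z}.
\end{equation}

\begin{lemma}\label{lem_flat}
There is a flat $A$ of dimension $\delta$, with $(d+1)/2<\delta\le d$ and $X_A\ne\varnothing$, such that
\begin{equation}\label{extremal}
\mu(Z)\le2\,\mu(A)\,\tau^{\dim Z-\delta}\quad\text{for every flat}\ Z.
\end{equation}
\end{lemma}

\begin{proof}
At least $M^{d+1}/N$ elements of $(\Omega/\bbZ)^{d+1}$ have the same sum of coordinates, say $s+\bbZ$. Each of these classes meets the hyperplane $H$ defined by $x_0+\dots+x_d=s$, so $\kappa(H)\ge M^{d+1}/N$. For integers $s_1,\dots,s_d\in[0,r]$, the vectors $(s_1,s_2-s_1,\dots,s_d-s_{d-1},-s_d)$ are distinct elements of $\Lambda_H\cap B_r$. Hence $\lambda(H)\ge1$ and $\mu(H)\ge M^{d+1}/N$.

By \eqref{mu_upper}, the supremum of $\mu(Z)\tau^{-\dim Z}$ over all flats is finite. Choose a flat $A$ for which this quantity is at least half of the supremum. Then \eqref{extremal} holds, and its case $Z=H$ gives
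\[
(2M)^\delta\ge\mu(A)\ge\frac{M^{d+1}}{2N\tau^d}>(2M)^{(d+1)/2},
\]
the last inequality being a consequence of \eqref{hypo}. Thus $\mu(A)>0$ and $\delta>(d+1)/2$.
\end{proof}

We fix such a flat $A$ and write $\Lambda=\Lambda_A$ and $X=X_A$. Among $x_0,\dots,x_d$ we choose $\delta$ coordinates $y_1,\dots,y_\delta$ which form a system of affine coordinates on $A$. The function to be interpolated is
\[
G(x):=g(x_0)\,g(x_1)\cdots g(x_d).
\]
For $x\in X$, the number $G(x)$ is a non-zero element of $K$ of degree at most $D^{d+1}$.

Let $n$ be a positive integer, and put
\[
E:=Jn\quad\text{and}\quad L:=E^\delta J .
\]
For a set $S\subset X\cap B_{(d+2)n}$ with $L$ elements, define
\begin{equation}\label{def_Delta}
\Delta_n=\Delta_n(S):=\det\bigg(\binom{y_1}{m_1}\cdots\binom{y_\delta}{m_\delta}\,G(x)^j\bigg)\in K .
\end{equation}
Here the rows are indexed by the points $x\in S$, and the columns by the tuples $(m_1,\dots,m_\delta,j)$ with $0\le m_i<E$ and $0\le j<J$.

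We measure the $p$-adic size of $\Delta_n$ against the size of its rows. Normalise the absolute value on $\Qbar_p$ by $|p|_p=1/p$. If $\Delta_n\ne0$, we set
\begin{equation}\label{def_U}
U_\sigma:=\log\frac{\prod_{x\in S}\max\big(1,|\sigma G(x)|_p\big)^{J-1}}{|\sigma\Delta_n|_p}
\quad\text{and}\quad
U_n:=\frac1{[K:\bbQ]}\sum_\sigma U_\sigma ,
\end{equation}
where $\sigma$ runs through the embeddings of $K$ into $\Qbar_p$.

In what follows, $n$ tends to infinity while all the other data remain fixed. The constants implied by $O(\,\cdot\,)$, and the meaning of `$n$ sufficiently large', may depend on these data but not on $S$. The constants $c_1,c_2,c_3\ge1$ depend on $p$ alone.

\section{Arithmetic estimates}\label{sec3}

Let $h$ denote the absolute logarithmic Weil height, of an algebraic number or of a point in projective space. If $\alpha\in\frac1b\bbZ$ for a positive integer $b$, then
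\[
b^{2m}\binom\alpha m\in\bbZ\quad\text{and}\quad\bigg|\binom\alpha m\bigg|\le2^{|\alpha|+m}\qquad\text{for all}\ m\in\bbZ_{\ge0}.
\]
The first property holds because $\binom\alpha m$ is integral at the primes not dividing $b$, while the exponent of any prime in $m!$ is at most $m$. The second follows on comparing with the coefficient of $z^m$ in $(1-z)^{-|\alpha|}$ and taking $z=1/2$. Consequently,
\begin{equation}\label{h_binom}
h\bigg(\binom\alpha k\bigg)\le h\bigg(\binom\alpha0:\binom\alpha1:\dots:\binom\alpha k\bigg)\le2k\log b+(|\alpha|+k)\log2 .
\end{equation}

The next lemma is the only place where we use that the sum of the coordinates is constant on $A$.

\begin{lemma}\label{lem_height}
For $n$ sufficiently large and all $x\in X\cap B_{(d+2)n}$, we have
\[
h\big(G(x)\big)\le c_1d^2n\log N .
\]
\end{lemma}

\begin{proof}
Write $x_i=\theta_i+k_i$ with $\theta_i\in\Omega\cap[0,1)$ and $k_i\in\bbZ$. Then
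\[
G(x)=\prod_{i=0}^dg(\theta_i)\cdot\prod_{i=0}^d\rho_{k_i}(\theta_i),
\]
and the first product takes finitely many values. Moreover,
\begin{equation}\label{sum_k}
\sum_{i=0}^dk_i=O(1)\quad\text{and}\quad\sum_{i=0}^d|k_i|\le(d+1)(d+2)n\le3d^2n .
\end{equation}
For $k\ge0$ we have
\begin{align*}
\rho_k(\theta)&=\pm\big(q^kk!\big)^{\varphi(q)}\prod_j\binom{-\theta-j/q}{k},\\
\rho_{-k}(\theta)^{-1}&=\pm\big(q^kk!\big)^{\varphi(q)}\prod_j\binom{\theta+j/q-1}{k},
\end{align*}
where $j$ runs through the $\varphi(q)$ integers in $(0,q)$ that are coprime to $p$. If $\theta\in\Omega\cap[0,1)$, then by \eqref{h_binom} each of these binomial coefficients has height at most $k\log(2N^2q^2)+O(1)$. By \eqref{sum_k}, the powers of $q$ contribute $O(1)$ to $h(G(x))$.

It remains to treat the factorials. Let $k_+$ be the sum of the positive $k_i$, and let $-k_-$ be the sum of the negative ones. The number
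\[
\prod_{k_i>0}k_i!\Big/\prod_{k_i<0}|k_i|!
\]
is the product of $k_+!/k_-!$ and a quotient of two multinomial coefficients, which are integers bounded by $(d+1)^{k_-}$ and $(d+1)^{k_+}$. Since $k_+-k_-=O(1)$, the height of $k_+!/k_-!$ is $O(\log n)$. Altogether,
\[
h\big(G(x)\big)\le\varphi(q)\cdot3d^2n\cdot\log\big(2N^2q^2(d+1)\big)+O(\log n),
\]
and the lemma follows because $d\le N$.
\end{proof}

We can now bound $U_n$ from above.

\begin{proposition}\label{prop_ari}
If $n$ is sufficiently large and $\Delta_n\ne0$, then
\[
U_n\le c_2\,d^2EL\log N .
\]
\end{proposition}

\begin{proof}
Let $\mathbf r(x)$ be the row of the matrix in \eqref{def_Delta} indexed by $x$. It is the tensor product of the $\delta$ vectors $\big(\binom{y_i}m\big)_{0\le m<E}$ and the vector $(G(x)^j)_{0\le j<J}$. Heights add under tensor products, so \eqref{h_binom} and Lemma~\ref{lem_height} give
\begin{align*}
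h\big(\mathbf r(x)\big)&\le d\big(2E\log N+((d+2)n+E)\log2\big)+Jc_1d^2n\log N\\
&\le(c_1+3)\,d^2E\log N .
\end{align*}
At every place of $K$, the absolute value of $\Delta_n$ is at most the product of the maximum norms of the rows, multiplied by $L!$ if the place is archimedean. We use this inequality at the places not dividing $p$. Since $y_i\in\bbZ_p$, the numbers $\binom{y_i}m$ belong to $\bbZ_p$, and they equal $1$ for $m=0$. Hence the $p$-adic maximum norm of $\sigma\mathbf r(x)$ is exactly $\max(1,|\sigma G(x)|_p)^{J-1}$. The product formula now yields
\[
U_n\le\sum_{x\in S}h\big(\mathbf r(x)\big)+\log L!\,.
\]
As $\log L!=O(L\log n)$, we may take $c_2=c_1+4$.
\end{proof}

\section{Analytic behaviour}\label{sec4}

The analyticity of $g$ forces $U_n$ to be large. An embedding $\sigma$ need not respect the values of $G$, so we only use the rows that it leaves unchanged.

\begin{proposition}\label{prop_ana}
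If $\Delta_n\ne0$, then
\[
U_n\ge\bigg(\frac{J^{1/d}}{2D^{d+3}}-2d\bigg)EL\log p .
\]
\end{proposition}

\begin{proof}
With the same rows and columns as in \eqref{def_Delta}, put
\[
\Delta_n':=\det\big((py_1)^{m_1}\cdots(py_\delta)^{m_\delta}\,G(x)^j\big).
\]
The passage from binomial polynomials to monomials is triangular, and therefore
\[
\Delta_n'=\Delta_n\cdot\prod_{(m_1,\dots,m_\delta,j)}\ \prod_{i=1}^\delta p^{m_i}m_i!\,.
\]
The exponent of $p$ in $p^mm!$ is at most $2m$. Hence, for every $\sigma$,
\begin{equation}\label{change}
|\sigma\Delta_n|_p\le p^{2d(E-1)L}\,|\sigma\Delta_n'|_p .
\end{equation}

Fix a point $x^*\in X$ and a basis $b_1,\dots,b_\delta$ of $\Lambda$. If $x\in X$, then $N(x-x^*)\in\Lambda$, so that
\[
x=x^*+u_1b_1+\dots+u_\delta b_\delta\quad\text{with}\quad u=(u_1,\dots,u_\delta)\in\bbZ_p^\delta .
\]
Each $px_i$ is thus the sum of a constant in $p\bbZ_p$ and a linear form in $w=pu$ with integer coefficients. By \eqref{analytic}, each column of the matrix defining $\Delta_n'$ consists of the values, at the points $w=pu\in p\bbZ_p^\delta$, of one power series in $\bbZ_p[[w_1,\dots,w_\delta]]$.

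Consider a minor of order $\ell$ of this matrix. Expanding the power series and applying the Cauchy--Binet formula, we write it as a convergent sum indexed by the sets of $\ell$ distinct monomials in $w$. The $p$-adic valuation of each term is at least the sum of the degrees of its monomials. There are at most $(s+1)^\delta$ monomials of degree at most $s$, so the $i$-th smallest of these degrees is at least $i^{1/\delta}-1$. The valuation of the minor is therefore at least
\begin{equation}\label{minor}
\sum_{i=1}^\ell\big(i^{1/\delta}-1\big)\ge\tfrac12\,\ell^{1+1/\delta}-\ell .
\end{equation}

Let $\ell_\sigma$ be the number of points $x\in S$ with $\sigma G(x)=G(x)$. The corresponding rows are unchanged by $\sigma$. Apply the Laplace expansion to $\sigma\Delta_n'$ along these rows, using \eqref{minor} for them and the bound $\max(1,|\sigma G(x)|_p)^{J-1}$ for the entries of the other rows. Together with \eqref{change}, this gives
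\begin{equation}\label{U_sigma}
U_\sigma\ge\Big(\tfrac12\,\ell_\sigma^{1+1/\delta}-2dEL\Big)\log p .
\end{equation}

For a given $x\in S$, the proportion of embeddings $\sigma$ with $\sigma G(x)=G(x)$ is the reciprocal of the degree of $G(x)$. The mean value of $\ell_\sigma$ is consequently at least $LD^{-d-1}$. By convexity, the mean value of $\ell_\sigma^{1+1/\delta}$ is at least
\[
\big(LD^{-d-1}\big)^{1+1/\delta}=\frac{EL\,J^{1/\delta}}{D^{d+1+(d+1)/\delta}}\ge\frac{EL\,J^{1/d}}{D^{d+3}},
\]
where we used $(d+1)/2<\delta\le d$. Averaging \eqref{U_sigma} over $\sigma$ completes the proof.
\end{proof}

\section{Non-vanishing}\label{sec5}

It remains to find a set $S$ with $\Delta_n(S)\ne0$. We first use \eqref{extremal} to show that a polynomial of small degree cannot vanish on $X$ throughout a large box. This step involves only the periodicity of $X$. We then reduce the general case to it by eliminating $G$ through its functional equation. We denote by $\overline A$ the affine space obtained from $A$ by extending scalars to $\Qbar$.

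\subsection{Polynomials vanishing on a periodic set}

We need two standard facts. The first is a form of B\'ezout's inequality. If $T\ge1$ and $V\subset\overline A$ is defined by polynomials of degree at most $T$, then
\begin{equation}\label{bezout}
\sum_WT^{\dim W-\delta}\le1,
\end{equation}
where $W$ runs through the irreducible components of $V$. Indeed, the sum $\sum_W(\deg W)\,T^{\dim W}$ equals $T^\delta$ for $\overline A$ itself, and does not increase when one intersects with a hypersurface of degree at most $T$.

The second is Blichfeldt's inequality \cite{Bli1921}: a convex body $C\subset\bbR^e$ containing $e+1$ affinely independent points of $\bbZ^e$ contains at most $e!\operatorname{vol}(C)+e$ points of $\bbZ^e$. Under this hypothesis we also have $e!\operatorname{vol}(C)\ge1$. It follows that if $Z$ is a flat of dimension $e$, and $\Lambda_Z\cap B_r$ contains $e$ linearly independent vectors, then
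\begin{equation}\label{blichfeldt}
|\Lambda_Z\cap B_r|\le(e+1)!\,\lambda(Z)\,r^e .
\end{equation}
This is trivially true for $e=0$.

\begin{lemma}\label{lem_zero}
For $n$ sufficiently large, no non-zero polynomial function on $\overline A$ of degree at most $tn$ vanishes on $X\cap B_{(d+1)n}$.
\end{lemma}

\begin{proof}
Suppose that $P$ is such a polynomial. For $0\le j\le\delta$, let
\[
V_j:=\big\{x\in\overline A:\ P(x+v)=0\ \text{for all}\ v\in\Lambda\cap B_{jn}\big\}.
\]
These are proper subvarieties of $\overline A$ defined by polynomials of degree at most $tn$, and
\begin{equation}\label{chain}
V_{j+1}+v\subset V_j\quad\text{for all}\ v\in\Lambda\cap B_n .
\end{equation}
Since $n$ is large, each of the $\kappa(A)$ cosets of $\Lambda$ in $X$ has a representative in $B_n$.

\smallskip
\emph{Step 1: a component with many translates.}
Let $x\in B_n$ be one of these representatives. The set $F_j:=x+(\Lambda\cap B_{(\delta-j)n})$ is contained in $V_j$. Denote by $e_j$ the largest dimension of a component of $V_j$ that meets $F_j$. Then
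\[
\delta-1\ge e_0\ge e_1\ge\dots\ge e_\delta\ge0,
\]
so that $e_j=e_{j+1}=:e$ for some $j<\delta$. Let $W$ be a component of $V_{j+1}$ of dimension $e$ containing a point $x'\in F_{j+1}$. For $v\in\Lambda\cap B_n$, the irreducible variety $W+v$ lies in $V_j$ by \eqref{chain}, and it meets $F_j$. Its dimension is $e_j$, so it is a component of $V_j$.

Let $\nu(W)$ be the number of distinct translates $W+v$ with $v\in\Lambda\cap B_n$, and let $\Lambda'$ be the stabiliser of $W$ in $\Lambda$. Two such vectors give the same translate only if their difference lies in $\Lambda'\cap B_{2n}$. With \eqref{bezout}, we obtain
\begin{equation}\label{nu}
\frac{\lambda(A)\,n^\delta}{2\,|\Lambda'\cap B_{2n}|}\le\frac{|\Lambda\cap B_n|}{|\Lambda'\cap B_{2n}|}\le\nu(W)\le(tn)^{\delta-e}.
\end{equation}

\smallskip
\emph{Step 2: the component is a flat.}
If $\Lambda'\cap B_{2n}$ spanned a space of dimension less than $e$, it would have at most $(4n+1)^{e-1}$ elements. This contradicts \eqref{nu} as soon as $n$ is large in terms of $A$ and $t$. So $\Lambda'\cap B_{2n}$ contains $e$ linearly independent vectors. Now $W$ is irreducible of dimension $e$ and contains the Zariski closure of $x'+\Lambda'$. It is therefore the extension to $\Qbar$ of a flat $Z\subset A$ of dimension $e$, with $x'\in Z$ and $\Lambda_Z=\Lambda'$.

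By \eqref{nu} and \eqref{blichfeldt},
\[
\nu(W)\ge\frac{\lambda(A)}{\lambda(Z)}\cdot\frac{n^{\delta-e}}{2^{e+1}(e+1)!},
\]
while \eqref{extremal} can be written as
\[
\frac{\lambda(A)}{\lambda(Z)}\ge\frac{\kappa(Z)}{2\kappa(A)}\,\tau^{\delta-e}.
\]
Since $e<\delta\le d$ and $\tau\ge t$, we conclude that
\begin{equation}\label{weight}
\nu(W)\,(tn)^{e-\delta}\ge\frac{\kappa(Z)}{\kappa(A)}\cdot\frac{\tau}{2^{d+1}d!\,t}.
\end{equation}

\smallskip
\emph{Step 3: counting.}
We have attached to every coset of $\Lambda$ in $X$ a flat that meets it. Among these flats, keep one from each class under translation by $\Lambda$. Translates by $\Lambda$ meet the same cosets, so every coset in $X$ meets a flat that has been kept. A coset of $\Lambda$ which meets $Z$ does so in exactly one coset of $\Lambda_Z$. Hence $\sum_Z\kappa(Z)\ge\kappa(A)$, the sum being taken over the flats kept.

The translates counted by $\nu(W)$ for these flats are pairwise distinct, and each of them is a component of one of $V_0,\dots,V_{\delta-1}$. Summing \eqref{weight} and applying \eqref{bezout} to each $V_j$, we find that
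\[
\frac\tau{2^{d+1}d!\,t}\le\delta\le d .
\]
Thus $\tau/t\le2^{d+1}d^d<(4d)^d$, in contradiction with \eqref{def_tau}.
\end{proof}

\subsection{Elimination of the gamma factors}

For $v=(v_0,\dots,v_d)\in\Lambda$, put $R_v(x):=\prod_{i=0}^d\rho_{v_i}(x_i)$. None of the linear factors of its numerator and denominator vanishes at a point of the non-empty set $X$. So $R_v$ defines a non-zero element of the function field $\mathcal F$ of $\overline A$, and
\begin{equation}\label{G_shift}
G(x+v)=R_v(x)\,G(x)\quad\text{for all}\ x\in X .
\end{equation}
On some flats, $R_v$ is the shift quotient of a rational function. This happens, for example, if the coordinates can be grouped in pairs with sum zero. The lower bound for $\delta$ in Lemma~\ref{lem_flat} rules out all such degeneracies.

\begin{lemma}\label{lem_no_solution}
There exists $v\in\Lambda$ such that, for all positive integers $k$ and $m$, the equation
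\begin{equation}\label{diff_eq}
f(x+kv)=R_{kv}(x)^m\,f(x)
\end{equation}
has no non-zero solution $f\in\mathcal F$.
\end{lemma}

\begin{proof}
The restrictions of $x_0,\dots,x_d$ to the vector space $A-A$ span its dual. The non-zero ones therefore fall into at least $\delta$ classes under proportionality. Since $2\delta>d+1$, one of these classes has a single member, which we may take to be $x_0$. Choose $v\in\Lambda$ with $v_0>0$.

For $f\in\mathcal F^\times$, let $\omega(f)$ be the sum of the orders of $f$ along the hyperplanes of $\overline A$ given by
\[
x_0=l-\frac1q,\qquad l\in\bbZ .
\]
Then $\omega\colon\mathcal F^\times\to\bbZ$ is a homomorphism, and it is invariant under translation by $\Lambda$. For $i\ne0$, the coordinate $x_i$ is either constant on $A$, or its level sets are not parallel to those of $x_0$. In both cases $\omega(\rho_{kv_i}(x_i))=0$. The polynomial $\rho$ has exactly one zero in $\bbZ-1/q$, and this zero is simple. Hence $\omega(R_{kv})=kv_0$. Applying $\omega$ to \eqref{diff_eq} would give $mkv_0=0$, which is false.
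\end{proof}

\begin{proposition}\label{prop_nonvanishing}
For every sufficiently large $n$, there is a set $S\subset X\cap B_{(d+2)n}$ with $L$ elements such that $\Delta_n(S)\ne0$.
\end{proposition}

\begin{proof}
Suppose not. Then the $L$ functions defining the columns in \eqref{def_Delta} are linearly dependent on $X\cap B_{(d+2)n}$. Regarding $K$ as a subfield of $\Qbar$, we obtain a non-zero polynomial $\Phi(x,Y)$, of degree at most $dE$ in $x\in\overline A$ and of degree less than $J$ in $Y$, such that
\begin{equation}\label{Phi_vanishes}
\Phi\big(x,G(x)\big)=0\quad\text{for all}\ x\in X\cap B_{(d+2)n}.
\end{equation}
As $G$ does not vanish, we may assume that $Y$ does not divide $\Phi$. Since $dE\le tn$, Lemma~\ref{lem_zero} shows that $\Phi$ has positive degree in $Y$.

Take $v$ from Lemma~\ref{lem_no_solution}, and let $\psi$ be the automorphism of the ring $\mathcal F[Y]$ given by $x\mapsto x+v$ and $Y\mapsto R_v(x)Y$. Its powers satisfy $\psi^k(Y)=R_{kv}(x)Y$. We claim that
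\[
\Phi,\ \psi\Phi,\ \dots,\ \psi^{J-1}\Phi
\]
have no common irreducible factor in $\mathcal F[Y]$. Let $\Psi$ be such a factor, monic and of degree $m\ge1$. The $J$ irreducible polynomials $\psi^{-i}\Psi$, where $0\le i<J$, all divide $\Phi$, whose degree is less than $J$. Two of them are therefore proportional. Comparing leading coefficients, we get $\psi^k\Psi=R_{kv}^m\Psi$ for some $k\ge1$. The constant term of $\Psi$ is non-zero because $Y\nmid\Phi$, and it satisfies \eqref{diff_eq}. This contradicts Lemma~\ref{lem_no_solution} and proves the claim.

For $1\le k<J$, let $\Phi_k$ be the product of $\psi^k\Phi$ and the $(J-1)$-th power of the denominator of $R_{kv}$. It is a polynomial of degree at most $dE+O(1)$ in $x$ and less than $J$ in $Y$. If $n$ is so large that $Jv\in B_n$, then \eqref{G_shift} and \eqref{Phi_vanishes} give
\[
\Phi_k\big(x,G(x)\big)=0\quad\text{for all}\ x\in X\cap B_{(d+1)n}.
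\]
By the claim, the $\Qbar$-linear combinations of $\Phi_1,\dots,\Phi_{J-1}$ that are divisible by a given irreducible factor of $\Phi$ form a proper subspace. Hence some combination $\Phi^*$ is coprime to $\Phi$ in $\mathcal F[Y]$.

The resultant $P$ of $\Phi$ and $\Phi^*$ with respect to $Y$ is then a non-zero polynomial function on $\overline A$. It belongs to the ideal generated by $\Phi$ and $\Phi^*$ in the ring of polynomials in $x$ and $Y$, so it vanishes on $X\cap B_{(d+1)n}$. Finally,
\[
\deg P\le2(J-1)\big(dE+O(1)\big)\le2dJE=tn
\]
for large $n$. This contradicts Lemma~\ref{lem_zero}.
\end{proof}

\section{Proof of the main theorems}\label{sec6}

We begin with Theorem~\ref{gen_thm}. If $d>N$, the asserted bound exceeds $N$ and there is nothing to prove. So let $2\le d\le N$, and suppose that \eqref{hypo} holds for an integer $J\ge2$. For large $n$, Proposition~\ref{prop_nonvanishing} provides a non-zero determinant $\Delta_n$. Comparing Propositions~\ref{prop_ari} and~\ref{prop_ana}, and dividing by $EL$, we obtain
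\[
\bigg(\frac{J^{1/d}}{2D^{d+3}}-2d\bigg)\log p\le c_2\,d^2\log N .
\]
Therefore
\begin{equation}\label{J_bound}
J^{1/d}\le c_3\,d^2D^{d+3}\log N,\quad\text{where}\quad c_3:=2+\frac{2c_2}{\log p}
\end{equation}
depends only on $p$. Now choose
\[
J:=\big(\lfloor c_3\,d^2D^{d+3}\log N\rfloor+1\big)^d .
\]
For this value \eqref{J_bound} fails, and so does \eqref{hypo}. By \eqref{def_tau},
\begin{align*}
M_p(N,D)\le2\,(2N)^{2/(d+1)}\tau^2
&\le N^{2/(d+1)}\cdot16d^2(4d)^{2d}J^4\\
&\le N^{2/(d+1)}\,(4d)^{4d}\big(2c_3\,d^2D^{d+3}\log N\big)^{4d}.
\end{align*}
This is Theorem~\ref{gen_thm}, with $c=8c_3$.

To deduce Theorem~\ref{main_thm}, take $D=1$ and
\[
d=\bigg\lfloor\sqrt{\frac{\log N}{5\log\log N}}\bigg\rfloor .
\]
For large $N$ we have $d\ge2$ and $\log d\le\frac12\log\log N$, so that
\begin{align*}
\log M_p(N,1)&\le\frac{2\log N}{d+1}+4d\Big(\frac52\log\log N+\log c\Big)\\
&=\big(4\sqrt5+o(1)\big)\sqrt{\log N\,\log\log N}\quad\text{as}\ N\to\infty .
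\end{align*}
Since $4\sqrt5<9$, Theorem~\ref{main_thm} follows.

\end{document}
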